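# An extension criterion without resolution of singularities

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $k$ be a field of characteristic zero. By Hironaka's theorem, every $k$-variety can be replaced by a diagram of smooth ones. Guillén and Navarro Aznar [GN] drew a general principle from this: a cohomological functor on smooth $k$-schemes which has the exact sequence of a blow-up extends to all varieties, and the extension has an exact sequence for every proper modification. In its sheaf-theoretic form ([Vo], [CHSW]), the principle says that cdh sheafification does not change such a functor on smooth schemes.

The restriction on $k$ comes from resolution. Without it, the comparison has been obtained for particular functors, such as homotopy invariant motivic theories [Ci], differential forms in cohomological degree zero [HKK], and logarithmic forms [EM]. The general criteria of Khan [Kh] and Land–Tamme [LT] hold over any base, but they concern functors insensitive to nilpotents, which turn out to be cdh sheaves already. Resolution theorems for varieties over fields of positive characteristic have recently been announced (see [PS] and the announcement reported there). We do not use them.

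In this paper we prove a general comparison theorem in every characteristic, including mixed characteristic. Its simplest form is the following.

**Theorem.** *Let $B$ be a field, the ring $\mathbb Z$, or any Prüfer domain of finite dimension. Let $G$ be a contravariant functor from derived $B$-schemes to the derived $\infty$-category of abelian groups. Suppose that $G$ has the Mayer–Vietoris sequence for open subsets, commutes with filtered colimits of rings, and has the exact sequence of the blow-up of the origin of $\mathbb A^2$ after any base change.*

*Then there is a functor $G'$ on all $B$-schemes, with a morphism $G\to G'$ which is an equivalence on every smooth $B$-scheme, satisfying the following descent property.*

(D) *If $f:\widetilde X\to X$ is proper, $Y\to X$ is a closed immersion, both of finite presentation, and $f$ is an isomorphism over $X-Y$, then*
$$G'(X)\simeq G'(\widetilde X)\times_{G'(f^{-1}Y)}G'(Y).$$

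We assume no transfers, orientation, projective bundle formula or homotopy invariance, and we invert no prime. As in [GN], the target need not be additive: $G$ may take values in spaces, commutative algebras or categories. The hypotheses are also necessary, since a functor with the first two properties and (D) has the third.

The result falls short of the characteristic zero theory in two ways. First, $G$ must be given on all derived schemes, as the usual theories are, and we do not prove that $G'$ depends only on its values on smooth schemes. Second, we obtain no finiteness for $G'$ on singular schemes. In particular we do not construct Serre's virtual motive with integral coefficients.

The theorem follows from a statement of independent interest: *a morphism between two such functors which is an equivalence on valuation rings is an equivalence on smooth schemes.* Valuation rings were used as test objects for $K$-theory in [KM]. We reduce the statement to the affine line over a valuation ring, and pass from this line to its Riemann–Zariski space by treating the irreducible polynomials one at a time, in order of degree. Euclidean division shows that each step is the base change of a toric modification. This computation is close to the theory of key polynomials of MacLane and Vaquié ([ML], [Va]). The use of toric resolution to obtain descent in any characteristic goes back to [CHWW].

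In §1 we introduce the functors in question, and in §2 we prove the criterion. We apply it to the filtered de Rham algebra in §3, to perfect complexes and vector bundles in §4, and to localizing invariants in §5.

## 1. Excisive functors

**(1.1)** All schemes are quasi-compact and quasi-separated. Derived schemes are those built from simplicial commutative rings, and base changes are derived. We write $G(A)$ for $G(\operatorname{Spec}A)$.

We use the valuative dimension of a scheme [EHIK, §2.3]. It bounds the Krull dimension, and equals it for noetherian schemes and for schemes whose local rings are valuation rings. It is invariant under modifications and remains finite for schemes of finite type.

If $S$ has finite valuative dimension, every valuation ring $W$ over $S$ is a filtered union of valuation rings of finite rank over $S$, which can be taken henselian if $W$ is. Indeed, let $\kappa$ be the residue field of $S$ at the image of the generic point. It suffices to intersect $W$ with the relatively algebraically closed subfields of $\operatorname{Frac}W$ of finite transcendence degree over $\kappa$.

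**(1.2) Definition.** Let $\mathbf D$ be a compactly generated $\infty$-category. An *excisive functor on $S$* is a contravariant functor $G$ from derived $S$-schemes to $\mathbf D$ satisfying the following conditions.

- **(F1)** $G(\emptyset)$ is final, and $G(U\cup U')\simeq G(U)\times_{G(U\cap U')}G(U')$ for quasi-compact opens $U,U'$.
- **(F2)** $G$ takes cofiltered limits with affine transition maps to colimits.
- **(F3)** For every affine derived $S$-scheme $T$ and every morphism $T\to\mathbb A^2_{\mathbb Z}$, the functor $G$ takes the base change to $T$ of
$$\begin{array}{ccc}\mathbb P^1&\to&\mathrm{Bl}_0\mathbb A^2\\ \downarrow&&\downarrow\\ \{0\}&\to&\mathbb A^2\end{array}$$
to a cartesian square.

The squares in (F3) are the derived blow-ups of [KST], in codimension two.

**(1.3)** Let $f:X\to S$ be a morphism. An excisive functor on $S$ restricts to one on $X$. If $G$ is excisive on $X$, then $f_*G(T)=G(T\times_SX)$ is excisive on $S$.

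The functors $\operatorname{Map}(c,-)$, with $c$ compact in $\mathbf D$, preserve limits and filtered colimits, and together detect equivalences. In the proofs we may therefore assume that $\mathbf D$ is the category of spaces. We often use that filtered colimits of spaces commute with finite limits.

**(1.4)** On a spectral space of finite Krull dimension, a morphism of sheaves of spaces is an equivalence if it is one on stalks [CM, Theorem 3.12].

We apply this to cofiltered systems $Y=(Y_i)$ of derived schemes, whose transition maps need not be affine. The space $|Y|=\varprojlim|Y_i|$ is spectral. A quasi-compact open $U\subset|Y|$ comes from opens $U_i\subset Y_i$ for large $i$, and we put
$$G(U)=\varinjlim G(U_i).$$
By (F1) this defines a sheaf on $|Y|$. By (F2) its stalk at $y$ is the value of $G$ on the local ring $\varinjlim\mathcal O_{Y_i,y_i}$.

**(1.5)** The rh topology is generated by open covers and the pairs $\{\widetilde X,Y\}$ of (D). Adding Nisnevich covers gives the cdh topology.

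Let $G$ be excisive on $S$, and let $\tau$ be one of these topologies. Sheafify $G$ on ordinary $S$-schemes of finite presentation, extend the result to all $S$-schemes by (F2), and then to derived schemes by classical truncation. We obtain a morphism $G\to G^\tau$, and $G^\tau$ satisfies (F1), (F2) and (D) [EHIK, §2.1]. The truncation of a square of (F3) is a square of (D), so $G^\tau$ is excisive.

**Lemma.** *The morphism $G\to G^{rh}$ is an equivalence on valuation rings. If $G$ satisfies Nisnevich descent and $S$ has finite valuative dimension, so is $G\to G^{cdh}$.*

*Proof.* Valuation rings define points of the rh topos, and henselian valuation rings define points of the cdh topos ([GK]; see [EHIK, §2.1]). Sheafification preserves stalks. This proves the first assertion, and the second for henselian rings.

For an arbitrary valuation ring $W$, we may assume finite rank by (1.1). Equivalences on the small Nisnevich site of $W$ are then detected on stalks [CM, Theorem 3.18], and these are values on henselian valuation rings. ∎

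**(1.6)** Let $T$ be the toric scheme, over any ring, of a finite regular fan. By a *stratum* we mean the orbit closure attached to a cone. A family $D$ of strata is *closed* if it contains every stratum lying in one of its members. For $G$ excisive on $T$, put
$$G\langle D\rangle=\varprojlim_{S\in D}G(S).$$
If $D$ has a largest member $S$, this is $G(S)$. For closed families $D_1,D_2$ we have
$$G\langle D_1\cup D_2\rangle=G\langle D_1\rangle\times_{G\langle D_1\cap D_2\rangle}G\langle D_2\rangle.\tag{1}$$
For a toric morphism $\pi:T'\to T$, let $\pi^{-1}D$ be the family of strata which map into a member of $D$. This operation preserves unions and intersections.

**Lemma.** *Let $\pi:T'\to T$ be a sequence of blow-ups of strata of codimension two, each lying over a member of $D$. Then*
$$\begin{array}{ccc}G(T)&\to&G(T')\\ \downarrow&&\downarrow\\ G\langle D\rangle&\to&G\langle\pi^{-1}D\rangle\end{array}$$
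*is cartesian.*

*Proof.* It suffices to treat one blow-up, with centre $C\in D$. For a closed family $D_1$, let $D_1^C$ consist of its members contained in $C$. We claim that
$$\begin{array}{ccc}G\langle D_1\rangle&\to&G\langle\pi^{-1}D_1\rangle\\ \downarrow&&\downarrow\\ G\langle D_1^C\rangle&\to&G\langle\pi^{-1}D_1^C\rangle\end{array}$$
is cartesian. The squares for $D$ and for the family of all strata have the same bottom row, so the claim implies the lemma.

By (1) and induction on the size of $D_1$, we may assume that $D_1$ has a largest member $S$. The claim is clear if $S\subset C$ or $S\cap C=\emptyset$. If $S\cap C$ has codimension two in $S$, it follows from (F3) and (F1).

Suppose that $S\cap C$ has codimension one in $S$. Then $\pi^{-1}D_1$ has two maximal members: the strict transform of $S$, which is isomorphic to $S$, and a $\mathbb P^1$-bundle $E$ over $S\cap C$. They meet along a section of $E$. By (1),
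$$G\langle\pi^{-1}D_1\rangle=G(S)\times_{G(S\cap C)}G(E).$$
The base change of this space along $G(S\cap C)\to G(E)$ is $G(S)$, as required. ∎

## 2. The extension criterion

Call *Prüfer* a scheme of finite dimension whose local rings are valuation rings.

**(2.1) Theorem.** *Let $X$ be smooth over a Prüfer scheme, and let $\varphi:G\to H$ be a morphism of excisive functors on $X$. If $\varphi$ is an equivalence on every valuation ring over $X$, then $G(X)\to H(X)$ is an equivalence.*

Applying this to the morphisms of (1.5) gives the criterion.

**(2.2) Theorem.** *Let $S$ have finite valuative dimension and let $G$ be excisive on $S$. Then $G^{rh}$ satisfies* (D)*, and*
$$G(X)\xrightarrow{\ \sim\ }G^{rh}(X)$$
*for every $S$-scheme $X$ which is smooth over a Prüfer scheme. If $G$ satisfies Nisnevich descent, the same holds for $G^{cdh}$.*

**(2.3) Reduction of (2.1) to the affine line.** Call a scheme $X$ of finite valuative dimension *good* if the conclusion of (2.1) holds for every $\varphi$ on $X$ satisfying its hypothesis. Prüfer schemes are good by (1.4).

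Let $f:X\to S$ be smooth, with $S$ good. Suppose that $X_W$ is good for every valuation ring $W$ of finite rank over $S$. Given $\varphi$ on $X$, the morphism $f_*\varphi$ is an equivalence on these rings $W$. By (1.1) and (F2), it is an equivalence on all valuation rings over $S$. It is therefore an equivalence on $S$, and so $X$ is good.

If $f$ is étale, the schemes $X_W$ are Prüfer. Hence a scheme étale over a good scheme is good. We prove in (2.4) that $\mathbb A^1_W$ is good for $W$ of finite rank. It follows that affine spaces over a good scheme are good. A smooth scheme has a finite cover by opens étale over affine spaces, so (F1) gives (2.1).

**(2.4) The affine line.** Let $V$ be a valuation ring of finite rank $r$, with fraction field $K$. Well-order the monic irreducible polynomials of $K[t]$ as $(\psi_\alpha)_{\alpha<\Omega}$, with non-decreasing degrees and $\psi_0=t$. For $\alpha\le\Omega$, let $\Lambda_\alpha\subset K(t)^\times$ be the subgroup generated by $K^\times$ and the $\psi_\beta$ with $\beta<\alpha$.

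A finite family in $\Lambda_\alpha$ defines a rational map from $\mathbb A^1_V$ to a product of projective lines. The closures of the graphs of these maps form a cofiltered system $X_\alpha$, of dimension at most $r+1$. Its local rings are the local rings $R$ with $V[t]\subset R\subset K(t)$ such that:

- **(a)** for each $\lambda\in\Lambda_\alpha$, either $\lambda$ or $\lambda^{-1}$ belongs to $R$;
- **(b)** $R$ is a localization of $V[t][\Lambda_\alpha\cap R]$.

Thus $X_0=\mathbb A^1_V$, and the local rings of $X_\Omega$ are valuation rings.

**Proposition.** *Let $\varphi:G\to H$ be a morphism of excisive functors on $\mathbb A^1_V$ which is an equivalence on valuation rings. Then $\varphi$ is an equivalence on every quasi-compact open, and on every local ring, of every $X_\alpha$.*

*Proof.* We use induction on $r$. Let $R$ be a local ring of $X_\alpha$, with $\alpha<\Omega$. Let $Y$ be the system of closures over $\operatorname{Spec}R$ of the graphs of finite families in $\Lambda_{\alpha+1}$. We shall prove that
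$$\begin{array}{ccc}G(R)&\to&G(Y)\\ \downarrow&&\downarrow\\ H(R)&\to&H(Y)\end{array}\tag{2}$$
is cartesian.

This suffices. For a quasi-compact open $U\subset X_\alpha$ and $\beta\ge\alpha$, let $U_\beta$ be its preimage in $X_\beta$, and consider
$$G(U)\longrightarrow H(U)\times_{H(U_\beta)}G(U_\beta).$$
For $\beta=\alpha+1$ this is a morphism of sheaves on $X_\alpha$ whose stalks are the comparison maps of the squares (2). It is an equivalence by (1.4). By transfinite induction it is an equivalence for every $\beta$: at successors we compose cartesian squares, and at limit ordinals we take their filtered colimit. Finally, $\varphi$ is an equivalence on $U_\Omega$ by (1.4), and hence on $U$.

Write $\Lambda=\Lambda_\alpha$, $\psi=\psi_\alpha$ and $n=\deg\psi$, and let $\mathfrak m$ be the maximal ideal of $R$. If $\psi\in\Lambda R^\times$, then $Y=\operatorname{Spec}R$ and there is nothing to prove. We assume from now on that
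$$\psi\notin\Lambda R^\times.$$

**(2.4.1) Division by $\psi$.** If $\lambda-\mu=q\psi$ with $\lambda,\mu,q\in\Lambda$, then
$$q\psi/\mu\in\mathfrak m.\tag{3}$$
Indeed, one of $\lambda/\mu$ and $\mu/\lambda$, say $\rho$, lies in $R$. The element $1-\rho$ belongs to $\Lambda\psi$, so it is not a unit. Hence $\rho$ and $\rho^{-1}$ both lie in $1+\mathfrak m$.

Let $P$ be the set of non-zero polynomials of degree $<n$. It is contained in $\Lambda$. For $a,b\in P$, Euclidean division and (3) give
$$ab=c+q\psi,\qquad c\in P,\quad q\in P\cup\{0\},\quad q\psi/c\in\mathfrak m.\tag{4}$$
Similarly, a generator $\psi_\beta$ of $\Lambda$ of degree $n$ has the form
$$\psi_\beta=c+\psi,\qquad c\in P,\quad\psi/c\in\mathfrak m.\tag{5}$$

By (a), the group $\Gamma=\Lambda/(\Lambda\cap R^\times)$ is totally ordered. Let $\Gamma_+$ be its monoid of non-negative elements and $v:\Lambda\to\Gamma$ the projection. Identify $P\cup\{0\}$ with the field $L=K[t]/(\psi)$. By (4),
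$$V_\psi=(P\cup\{0\})\cap R$$
is a valuation ring of $L$, with valuation $v|_P$. By (5) its value group is all of $\Gamma$. It contains $V$ and $L/K$ is finite, so its rank is at most $r$.

We call the elements of $\Lambda_{\alpha+1}=\Lambda\times\psi^{\mathbb Z}$ *monomials*, and put
$$w(\lambda\psi^j)=(v(\lambda),j)\in\Gamma\oplus\mathbb Z.$$
Let $\Delta=\{v(\lambda):\psi/\lambda\in R\}$. This set is non-empty, because a non-zero constant multiple of $\psi$ lies in $V[t]$. For $\delta\in\Delta$ put
$$\xi_\delta=(-\delta,1),\qquad M_\delta=\Gamma_+\oplus\mathbb N\xi_\delta.$$
The monoids $M_\delta$ increase with $\delta$. Let $M$ be their union, and let $J=\{(\gamma,j)\in M:j>0\}$. Every monomial with $w\in M$ lies in $R$. If $I\subset\Gamma\oplus\mathbb Z$ satisfies $I+M\subset I$, we write $R_I\subset K(t)$ for the $R$-module generated by the monomials with $w\in I$.

**Lemma.** *We have $R/R_J=V_\psi$, and $R_I\cap R_{I'}=R_{I\cap I'}$ for all ideals $I,I'$ of $M$.*

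*Proof.* Every polynomial has a unique expansion $\sum a_j\psi^j$ with $a_j\in P\cup\{0\}$. Let $Q_I$ be the additive group of polynomials all of whose non-zero terms satisfy $w(a_j\psi^j)\in I$. By (4),
$$(a\psi^i)(b\psi^j)=c\psi^{i+j}+q\psi^{i+j+1},$$
where $v(c)=v(a)+v(b)$, and $w(q\psi/c)\in J$ if $q\neq0$. So $Q=Q_M$ is a subring of $R$, each $Q_I$ is an ideal of $Q$, and $Q/Q_J=V_\psi$. Uniqueness of expansions gives $Q_I\cap Q_{I'}=Q_{I\cap I'}$, and clearly $R_I=Q_IR$.

It remains to show that $R$ equals the localization $Q'$ of $Q$ at $\mathfrak m\cap Q$. Note that an element of $Q'$ which is a unit in $R$ is a unit in $Q'$.

If $c\in P$ and $c'\in P$ is its inverse in $L$, then (4) shows that $cc'$ is a unit of $Q'$. Suppose that $q,c\in P$ and $q\psi/c\in R$. Applying (4) to $qc'$ gives $qc'\psi\in Q$. Dividing by $cc'$, we get $q\psi/c\in Q'$.

Consequently the quotients $ab/c$ in (4) and $\psi_\beta/c$ in (5) are units of $Q'$. Thus $P\cdot Q'^\times$ is a group containing $\Lambda$. Since $P\cap R\subset Q$, we obtain $\Lambda\cap R\subset Q'$.

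Finally, $t\in Q$. This is clear if $n>1$. If $n=1$, write $t=\psi+a$ with $a\in K$. If $a\notin R$, then $\psi=-a(1-t/a)$ lies in $\Lambda R^\times$, which is excluded. So $a$ and $\psi$ lie in $R$, and hence in $Q$. Condition (b) now gives $R=Q'$. ∎

**(2.4.2) Tor-independence.** For $I\subset\Gamma\oplus\mathbb Z$, let $A[I]$ be the subgroup of the group ring $\mathbb Z[\Lambda_{\alpha+1}]$ spanned by the monomials with $w\in I$. Then $R$ is an $A[M]$-algebra.

**Lemma.** *If $I+M\subset I$, then $R\otimes^{\mathbf L}_{A[M]}A[I]=R_I$.*

*Proof.* By filtered unions and translation, we may assume that $I$ is an ideal of $M$ with $m$ generators. We use induction on $m$. The case $m=1$ holds because $R$ is a domain.

Write $I=I'\cup I''$, where $I'$ has $m-1$ generators and $I''$ is principal. Least common multiples exist in each $M_\delta$. Hence $I'\cap I''$ is an increasing union of ideals with $m-1$ generators, and the lemma holds for it. Tensor the exact sequence
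$$0\to A[I'\cap I'']\to A[I']\oplus A[I'']\to A[I]\to0$$
with $R$, and compare with
$$0\to R_{I'\cap I''}\to R_{I'}\oplus R_{I''}\to R_I\to0,$$
which is exact by (2.4.1). ∎

**(2.4.3) Toric approximation of $Y$.** Every finite subset of $\Gamma_+$ lies in a submonoid $F_0\subset\Gamma_+$ generated by finitely many $\mathbb Z$-independent elements. This is the Zariski–Perron lemma; see [El]. Thus the free monoids
$$F=F_0\oplus\mathbb N\xi_\delta$$
form a directed family with union $M$. Each $T_F=\operatorname{Spec}A[F]$ is an affine space over $\mathbb Z[\Lambda\cap R^\times]$. Let $Z_F\subset T_F$ be the hyperplane of $\xi_\delta$, whose ideal is $A[F\cap J]$.

Consider the pairs $i=(F_i,T_i)$, where $T_i\to T_{F_i}$ is a sequence of blow-ups of strata of codimension two lying over $Z_{F_i}$. Put $i\le j$ if $F_i\subset F_j$ and $T_j\to T_{F_i}$ lifts to $T_i$.

*Given $F$ and finitely many elements $g\in\Gamma\oplus\mathbb Z$, there is a pair $i$ with $F_i\supset F$ such that each $g$ lies in $F_i^{gp}$ and has constant sign on each cone of $T_i$.*

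To see this, write $g=\gamma+m\xi_\delta$, and enlarge $F_0$ so that it contains $\gamma$ or $-\gamma$, for each $g$. Then treat the $g$ in turn by the algorithm of [DP]. Among the two-dimensional cones on whose generators $g$ takes values $a>0$ and $-b<0$, subdivide one with $a+b$ maximal. Every new cone of this kind has a smaller sum, so the process ends. The form $\xi_\delta$ does not vanish on such a cone, because $\gamma$ has constant sign. Hence the centres lie over $Z_{F_i}$.

Applying this to the coordinates of the charts of two given $T_i$ shows that the pairs form a directed set.

Let $\Sigma$ be the inverse limit of the sets of cones of the $T_i$, each with the topology of toric opens. A point of $\Sigma$ determines compatible charts $\operatorname{Spec}A[N_i]\subset T_i$. The monoid $N=\bigcup N_i$ contains $M$, and satisfies $N\cup(-N)=\Gamma\oplus\mathbb Z$. The generizations of the point correspond to the prime ideals of $N$, that is, to the convex subgroups of $(\Gamma\oplus\mathbb Z)/N^\times$. This ordered group has rank at most $r+1$. So $\Sigma$ is a spectral space of finite dimension.

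Put $Y_i=\operatorname{Spec}R\times_{T_{F_i}}T_i$. The closure over $\operatorname{Spec}R$ of the graph of all the chart coordinates of $T_i$ maps to $T_i$. This gives a morphism of systems $Y\to(Y_i)$.

Take the direct images on $\Sigma$ of the sheaves which $G$ defines on these two systems. At the point with monoid $N$, their stalks are respectively
$$G(R_N)\qquad\text{and}\qquad G\bigl(R\otimes^{\mathbf L}_{A[M]}A[N]\bigr).$$
For the first, note that every monomial or its inverse lies in the ring $R_N$, so all graph closures over $R_N$ are trivial. The stalks agree by (2.4.2). By (1.4),
$$G(Y)=\varinjlim G(Y_i).$$

Let $D_i$ be the family of strata of $T_i$ lying over $Z_{F_i}$, and put
$$\partial G=\varinjlim_i\ \varprojlim_{S\in D_i}G\bigl(\operatorname{Spec}R\times_{T_{F_i}}S\bigr).$$
For $i\le j$, every member of $D_j$ maps into a smallest member of $D_i$. Thus the pairs $(i,S)$ form a category fibred over the set of indices, and the inner limit is functorial in $i$.

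Apply (1.6) to the direct image of $G$ along $\operatorname{Spec}R\to T_{F_i}$, and pass to the colimit. By (2.4.2) and (2.4.1),
$$\varinjlim G\bigl(\operatorname{Spec}R\times_{T_{F_i}}Z_{F_i}\bigr)=G(R/R_J)=G(V_\psi).$$
We obtain
$$G(R)=G(Y)\times_{\partial G}G(V_\psi),\tag{6}$$
and the same formula for $H$. Since $V_\psi$ is a valuation ring, $\varphi$ is an equivalence on it. To prove that (2) is cartesian, it remains to show that $\partial G\to\partial H$ is an equivalence.

**(2.4.4) The boundary.** Restricting the strata to toric opens exhibits $\partial G$ as the global sections of a sheaf on $\Sigma$. We compute its stalk at the point with monoid $N$.

The members of $D_i$ meeting the chart $\operatorname{Spec}A[N_i]$ correspond to the finite set $\mathcal P_i$ of prime ideals of $N_i$ containing $F_i\cap J$. The set $\varprojlim\mathcal P_i$ consists of the prime ideals of $N$ containing $J$. If it is empty, then $\mathcal P_i$ is empty for large $i$, and the stalk is final.

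Otherwise it has a smallest element $\mathfrak q$. Since the $\mathcal P_i$ are finite, for each $i$ there is $j\ge i$ such that every element of the image of $\mathcal P_j\to\mathcal P_i$ contains $\mathfrak q\cap N_i$. The transition from level $i$ to level $j$ therefore factors through restriction to the single stratum defined by $\mathfrak q\cap N_i$. So the stalk is $G(C)$, where
$$C=R\otimes^{\mathbf L}_{A[M]}\bigl(A[N]/A[\mathfrak q]\bigr).$$
We must show that $\varphi$ is an equivalence on $C$.

By (2.4.2), $C$ is the ordinary ring $R_N/R_{\mathfrak q}$. Put $N'=N-\mathfrak q$. This is a face of $N$, so $N'=N\cap N'^{gp}$ and $N'\cup(-N')=N'^{gp}$. Since $J\subset\mathfrak q$, we have
$$C=V_\psi\otimes_{A[\Gamma_+]}A[N'],$$
where the monomials with $w\in\mathfrak q$ act as zero on $A[N']$. The ring
$$V'=V_\psi\otimes_{A[\Gamma_+]}A[N'\cap\Gamma]$$
is obtained by localizing $V_\psi$ according to $N\cap\Gamma$, and then dividing by the prime ideal given by $\mathfrak q\cap\Gamma$. It is a valuation ring. If $N'\subset\Gamma$, then $C=V'$ and we are done.

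Suppose that $N'\not\subset\Gamma$. Then $\mathfrak q\cap\Gamma\ne\emptyset$. Otherwise $N'^{gp}$ would contain $\Gamma$ and have finite index in $\Gamma\oplus\mathbb Z$. A positive multiple of $\xi_\delta$ would then lie in $N'$, contrary to $J\subset\mathfrak q$. Hence $V'$ has rank less than $r$. In particular this case does not occur when $r=0$.

Write $N'^{gp}=\Gamma'\oplus\mathbb Z\sigma$, with $\Gamma'=N'^{gp}\cap\Gamma$ and $\sigma\in N'$. Choose a monomial $s$ with $w(s)=\sigma$. For each integer $m$, the set $\{\gamma\in\Gamma':\gamma+m\sigma\in N'\}$ is empty or a directed union of translates of $N'\cap\Gamma$. It follows that
$$C=\bigoplus_{m\in\mathbb Z}\mathfrak a_ms^m\subset K'[s,s^{-1}],$$
where $K'=\operatorname{Frac}V'$ and the $\mathfrak a_m$ are $V'$-submodules of $K'$.

This ring contains $V'[s]$ and is generated over it by elements of $K'^\times s^{\mathbb Z}$. It contains each element of that group or its inverse. By (a) and (b), its local rings are local rings of the system $X_1$ attached to $\mathbb A^1_{V'}$.

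The structure map of $C$ factors as $V[t]\to R\to V_\psi\to V'\to C$. We may therefore restrict $\varphi$ along $\mathbb A^1_{V'}\to\operatorname{Spec}V'\to\mathbb A^1_V$ and apply the induction hypothesis. Thus $\varphi$ is an equivalence on the local rings of $C$. Since $C$ has finite dimension, $\varphi$ is an equivalence on $C$ by (1.4).

By (1.4) on $\Sigma$, we get $\partial G\simeq\partial H$. With (6), this shows that (2) is cartesian. The proposition follows, and with it Theorems (2.1) and (2.2). ∎

**(2.5) Corollary.** *Let $f:X\to S$ be smooth, with $S$ of finite valuative dimension. Let $G$ be excisive on $X$ and satisfy Nisnevich descent. Then*
$$(f_*G)^{cdh}\xrightarrow{\ \sim\ }f_*(G^{cdh}).$$

*Proof.* Both sides are cdh sheaves satisfying (F2). The cdh topos of $S$ is coherent and hypercomplete [EHIK, §2.1 and Theorem B], so it suffices to compare them on henselian valuation rings $W$. By (1.1) we may take $W$ of finite rank. The map is then $G(X_W)\to G^{cdh}(X_W)$, which is an equivalence by (2.2). ∎

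Thus a projective bundle formula for $G$ passes to $G^{cdh}$ on singular schemes. For syntomic cohomology, a statement of this kind is one of the main steps in [EM].

**(2.6) Variants.** Let $G$ be excisive on $\operatorname{Spec}\mathbb Z$. By (F1) and (F2), Theorem (2.2) also holds for schemes which are locally cofiltered limits of affine schemes smooth over Prüfer schemes. These include smooth schemes over valuation rings of any rank. By Popescu's theorem, they also include regular noetherian schemes over a field. The argument does not cover all regular schemes of mixed characteristic.

## 3. Application to the filtered de Rham algebra

In characteristic zero, [GN, §§3–4] extend the de Rham algebra and the Hodge filtration to singular spaces. Theorem (2.2) gives both structures at once, over the integers.

**(3.1) Theorem.** *Let $B$ be a Prüfer domain of finite dimension. There is a contravariant functor $X\mapsto(\underline{DR}_m(X))_{m\ge1}$, from $B$-schemes to towers of $E_\infty$-algebras over $B$, which satisfies* (D) *and Nisnevich descent. For $X$ smooth over $B$ it is the tower $R\Gamma(X,\Omega^{<m}_{X/B})$.*

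*Proof.* Let $G(T)$ be the tower of quotients of the derived de Rham algebra of $T$ by the Hodge filtration. Conditions (F1)–(F3) and Nisnevich descent can be checked on the graded pieces $R\Gamma(T,\bigwedge^qL_{T/B})$. Only (F3) needs an argument.

The four terms of the square commute with sifted colimits of simplicial $B[x,y]$-algebras, as one sees from a finite affine cover. So it suffices to treat polynomial $B[x,y]$-algebras. There the statement is the blow-up formula for Hodge cohomology with smooth centre (see [BL, §9.4]). Put $\underline{DR}=G^{cdh}$ and apply (2.2). ∎

## 4. Application to perfect complexes and vector bundles

The next example is not detected by any underlying complex.

**(4.1) Theorem.** *Let $X$ be smooth over a Prüfer scheme. Then*
$$\operatorname{Perf}(X)\to\operatorname{Perf}^{cdh}(X)$$
*is an equivalence of $\infty$-categories. The same holds for the groupoid of vector bundles of rank $n$. In particular,*
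$$H^1_{Zar}(X,GL_n)=H^1_{cdh}(X,GL_n).$$

*Proof.* Nisnevich descent and (F2) are standard. Let $p:\widetilde T\to T$ be a blow-up as in (F3), with centre $Z$, exceptional divisor $j:E\to\widetilde T$ and projection $q:E\to Z$. By [Kh, Theorems B and C], the functors $p^*$ and $q^*$ are fully faithful. Their images have semi-orthogonal complements, each equivalent to $\operatorname{Perf}(Z)$, consisting respectively of the objects $j_*(q^*\mathcal M(-1))$ and $q^*\mathcal M(-1)$.

The conormal bundle of $E$ is $\mathcal O(1)$. Hence $j^*j_*(q^*\mathcal M(-1))$ is an extension of $q^*\mathcal M(-1)$ by $q^*\mathcal M[1]$. It follows that $j^*$ induces an equivalence
$$\operatorname{Perf}(\widetilde T)/\operatorname{Perf}(T)\xrightarrow{\ \sim\ }\operatorname{Perf}(E)/\operatorname{Perf}(Z).\tag{7}$$
So a perfect complex on $\widetilde T$ comes from $T$ exactly when its restriction to $E$ comes from $Z$. This is (F3) for $\operatorname{Perf}$.

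A perfect complex is a vector bundle of rank $n$ if and only if all its fibres are $n$-dimensional and concentrated in degree zero. Since $p$ is surjective, (F3) also holds for vector bundles. Now apply (2.2). ∎

## 5. Application to localizing invariants

**(5.1) Theorem.** *Let $\mathcal E$ be a localizing invariant of stable $\infty$-categories, with values in spectra, which commutes with filtered colimits. Put $\mathcal E(X)=\mathcal E(\operatorname{Perf}X)$.*

1. *The map $\mathcal E(X)\to\mathcal E^{cdh}(X)$ is an equivalence for $X$ smooth over a Prüfer scheme.*
2. *For a vector bundle $\mathcal V$ of rank $n$ on any scheme $S$ of finite valuative dimension,*
$$\mathcal E^{cdh}(\mathbb P(\mathcal V))\simeq\mathcal E^{cdh}(S)^{\oplus n}.$$

*Proof.* Nisnevich descent and (F3) hold by [LT, Lemma A.1], and (F2) holds by assumption. So the first assertion follows from (2.2). For $f:\mathbb P(\mathcal V)\to S$ we have $f_*\mathcal E\simeq\mathcal E^{\oplus n}$ by [Kh, Theorem B]. The second assertion follows from (2.5). ∎

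**(5.2) Remark.** The equivalence (7) is induced by pull-back, so it respects duality. The first assertion of (5.1) therefore also holds for invariants of categories with duality which commute with filtered colimits and have localization sequences. An example is non-connective Grothendieck–Witt theory when $2$ is invertible [Sch]. This theory has no orientation, and the criterion does not require one.
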